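# Ergodicity of irrational rotated odometers and of the Chamanara surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak a$ be the von Neumann–Kakutani map and $R_\alpha$ the rotation by $\alpha$. We prove that $\mathfrak a\circ R_\alpha$ is totally ergodic for almost every $\alpha$, and that the translation flow on every Chamanara surface is ergodic in almost every direction. Both follow from a theorem of Kerckhoff–Masur–Smillie type for surfaces glued from convex polygons with infinitely many sides. Its only hypothesis is a decay condition on the side lengths, which holds for exponential decay. We also show that the conclusion can fail for stretched-exponential decay, and for a complete parabolic surface of finite area. The main tool is a closing lemma for hyperelliptic surfaces whose leading constant does not depend on the genus.

## 1. Introduction

### 1.1. Previous results

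Kerckhoff, Masur and Smillie [KMS] proved that the flow on a compact translation surface is uniquely ergodic in almost every direction. Athreya and Boshernitzan [AB] deduced that, for every finite interval exchange $F$, the map $F\circ R_\alpha$ is uniquely ergodic for almost every $\alpha$. These proofs use recurrence in moduli space, which is not available in infinite genus.

The simplest infinite interval exchange is the von Neumann–Kakutani map
$$\mathfrak a(x)=x-1+3\cdot 2^{-k}\qquad\text{for } 1-2^{1-k}\le x<1-2^{-k},\quad k\ge1 .$$
Bruin and Lukina [BL1, BL2] studied *rotated odometers*, a class that includes $\mathfrak a\circ R_\alpha$ for rational $\alpha$. They proved that such a map is ergodic exactly when it has no periodic points, and that both cases occur. Their renormalization needs $\alpha$ to be rational, and they left irrational slopes open.

For infinite-genus surfaces of finite area, Treviño [Tr] proved ergodicity in a given direction under either of two assumptions: recurrence modulo the Veech group, or an integral condition on the geometry along the Teichmüller ray. Related results are due to Hooper [Ho], Lindsey–Treviño [LT] and Hooper–Treviño [HT]. Fougeron and Schmidhuber [FS] recently developed Rauzy–Veech induction in infinite type.

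The standard example is the Chamanara, or baker's, surface [Ch, DHV]. Its Veech group is finitely generated and of the second kind, so it renormalizes only a null set of directions. To my knowledge, ergodicity for a set of parameters of positive measure was known neither for this surface nor for $\mathfrak a\circ R_\alpha$. The recent proof of ergodicity for irrational triangular billiards [OAI] concerns flat surfaces with finitely many cone points.

### 1.2. New results

A *polygon* will mean a compact convex set $Q\subset\mathbb R^2$ with nonempty interior $Q^\circ$, together with a finite or infinite sequence of disjoint open segments $s_1,s_2,\ldots\subset\partial Q$ whose lengths add up to the perimeter. These segments are the *sides*. Adjacent sides may be collinear.

Take $Q^\circ\cup\bigcup_k s_k$ and a disjoint copy of its negative, and glue each $s_k$ to $-s_k$ by a translation. The result is a connected translation surface $M(Q)$ of finite area. Vertices do not belong to $M(Q)$.

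In each direction, almost every trajectory is defined for all time. Indeed, the omitted part of $\partial Q$ has length zero, and by Poincaré recurrence the successive crossing times have infinite sum. Ergodicity always refers to Lebesgue measure. Put
$$N(\varepsilon)=\min\Big\{n\ge1:\ \sum_{k>n}|s_k|\le\varepsilon\Big\}.$$

**Theorem A.** *Suppose that*
$$\int_1^\infty\frac{dt}{N(e^{-t})}=\infty. \tag{1}$$
*Then on $M(Q)$, and on each of its connected finite covers, the translation flow is ergodic in almost every direction.*

If $|s_k|=O(e^{-ck})$ for some $c>0$, then $N(e^{-t})=O(t)$ and (1) holds. No self-similarity or arithmetic assumption is needed.

A Chamanara surface is obtained by dividing two adjacent edges of a square into segments in geometric progression, and gluing each segment to its image under the central symmetry. Cutting along a diagonal exhibits it as $M(Q)$, where $Q$ is a triangle with subdivided edges.

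Next, let $\mathcal I$ be a family of disjoint open subintervals of $[0,1]$ of total length $1$. Let $J$ reflect each interval about its midpoint. Then $F_{\mathcal I}=1-J$ is the interval exchange that reverses the order of the intervals. The map $\mathfrak a$ has this form.

Let $Q_{\mathcal I}$ be the triangle with vertices $(0,1),(1,1),(1,0)$, with its top edge subdivided by $\mathcal I$. Then $M(Q_{\mathcal I})$ is the unit square with its vertical edges identified and its top glued to its bottom by $F_{\mathcal I}$. The return map to the bottom in direction $(\alpha,1)$ is $F_{\mathcal I}\circ R_\alpha$. On the cover obtained by stacking $d$ squares cyclically, the return map is $(F_{\mathcal I}\circ R_\alpha)^d$. Theorem A therefore gives the following.

**Corollary B.** *For almost every $\alpha$, all positive powers of $\mathfrak a\circ R_\alpha$ are ergodic. Every Chamanara surface, and each of its connected finite covers, is ergodic in almost every direction.*

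These examples have $N(\varepsilon)\asymp\log(1/\varepsilon)$. That growth rate is critical up to the power of the logarithm.

**Theorem C.** *There is a family $\mathcal I$ with $N(\varepsilon)\le(\log(1/\varepsilon))^{4+o(1)}$ such that $F_{\mathcal I}\circ R_\alpha$ is non-ergodic for almost every $\alpha$. Thus the sides of $Q_{\mathcal I}$ satisfy $|s_k|\le\exp(-k^{1/4-o(1)})$, yet the flow on $M(Q_{\mathcal I})$ is non-ergodic in almost every direction.*

One might hope to replace (1) by a qualitative assumption, such as parabolicity (see the discussion in [Tr]) or the absence of wild singularities. An elementary example rules this out for general translation surfaces.

**Proposition D.** *There is a connected, complete, parabolic translation surface of finite area, all of whose singularities are cone points of angle $6\pi$, on which the flow is non-ergodic in every direction.*

I do not prove unique ergodicity. The proof of Theorem A uses the hyperelliptic symmetry, so it does not cover $\mathfrak a\circ F\circ R_\alpha$ for an arbitrary finite interval exchange $F$.

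### 1.3. Method

Write $A_C$ for the area and $m_C$ for the modulus of a cylinder $C$. The proof of Theorem A has three steps.

1. Functions of the transverse coordinates of distinct cylinders have orthogonal gradients. Bessel's inequality then shows that $\sum A_C^2m_C$ is finite when taken over the badly distributed cylinders (§2).
2. For a polygon with $n$ sides, the cylinders through a given point with $m_C\ge e^{-T}$ satisfy $\sum m_C\ge c_1T-O(\log^5n)$, where $c_1$ is absolute (§3).
3. If ergodicity fails, a definite proportion of these cylinders is badly distributed. By Cauchy–Schwarz they contribute a constant times $T/N(e^{-T})$ to the sum in step 1, which contradicts (1) (§4).

The orthogonality in step 1 comes from the Stokes identity that also underlies Forni's Cauchy–Riemann theory [Fo]. Step 2 is inspired by Eskin, Kontsevich and Zorich [EKZ], who detect cylinders through the Laplacian along a Teichmüller disc. Earlier work on closed geodesics includes Vorobets's effective bounds [Vo], which depend on the genus, and the results of Nguyen, Pan and Su [NPS] on closed geodesics through a given point. None of these results is used below.

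## 2. Cylinders

Let $X$ be a connected noncompact translation surface of finite area, with all singular points removed. A *cylinder* is a connected component of the union of the closed geodesics in some direction $\theta_C\in\mathbb R/\pi\mathbb Z$. It is isometric to $(\mathbb R/\ell_C\mathbb Z)\times(0,w_C)$. Its area is $A_C=\ell_Cw_C$ and its modulus is $m_C=w_C/\ell_C$. Distinct parallel cylinders are disjoint.

**Lemma 1.** *Let $x\in X$. At most one cylinder through $x$ has modulus greater than $1$. For $0<m\le1$, the cylinders through $x$ of modulus at least $m$ have $m$-separated directions. Consequently, for every integer $T\ge1$,*
$$\sum_{C\ni x,\ e^{-T}\le m_C\le1}m_C\le e\pi T,\qquad \sum_{C\ni x,\ m_C\le1}m_C^2\le14 .$$

*Proof.* Let $C\ne C'$ contain $x$, and let $\vartheta$ be the angle between them. The closed geodesic of $C'$ through $x$ crosses $C$ completely, so $\ell_{C'}\sin\vartheta\ge w_C$. Likewise $\ell_C\sin\vartheta\ge w_{C'}$. Hence $\sin^2\vartheta\ge m_Cm_{C'}$, which proves the first two claims. In particular, at most $\pi e^k$ cylinders through $x$ have modulus in $[e^{-k},e^{1-k}]$. Now sum over $k\ge 1$. ∎

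Let $h_C$ equal $\min(y,w_C-y)$ on $C$, where $y$ is the transverse coordinate, and zero elsewhere. For a function $\phi$ put
$$\phi_C=\frac{\int\phi\,h_C}{\int h_C}.$$
This is a weighted mean of the averages of $\phi$ over the closed geodesics of $C$.

**Lemma 2.** *If $\phi\in C_c^\infty(X)$ is real and $\int\phi=0$, then $\sum_C A_C^2m_C\,\phi_C^2<\infty$.*

*Proof.* Let $C,C'$ be non-parallel cylinders with unit normals $\nu,\nu'$. Let $f,f'$ be smooth functions of their respective transverse coordinates, compactly supported in $C$ and $C'$. Then $\nabla f=a\nu$ and $\nabla f'=a'\nu'$ for scalar functions $a,a'$. By Stokes' theorem,
$$0=\int_X df\wedge df'=\det(\nu,\nu')\int_X aa'.$$
Thus $\int aa'=0$, so $\nabla f\perp\nabla f'$ in $L^2$. By approximation, $\nabla h_C\perp\nabla h_{C'}$. The same holds for distinct parallel cylinders, since they are disjoint.

As $X$ is connected and $\int\phi=0$, de Rham's theorem gives a compactly supported smooth vector field $V$ with $\operatorname{div}V=\phi$. We have
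$$\|\nabla h_C\|_2^2=A_C,\qquad \langle V,\nabla h_C\rangle=-\int\phi\,h_C=-\tfrac14A_Cw_C\,\phi_C .$$
Bessel's inequality gives $\sum_CA_Cw_C^2\phi_C^2\le16\|V\|_2^2$. Finally, $w_C^2=A_Cm_C$. ∎

## 3. A closing lemma uniform in the genus

Call a cylinder of $M(Q)$ *special* if it contains the midpoint of a side.

**Theorem 3.** *There are absolute constants $c_1,C_1>0$ with the following property. If $Q$ has $n<\infty$ sides, $x\in Q^\circ$ and $T>0$, then*
$$\sum_{\substack{C\ni x\ \mathrm{special}\\ m_C\ge e^{-T}}}m_C\ \ge\ c_1T-C_1\Big(\log^5n+\log\frac{\operatorname{area}Q}{\operatorname{dist}(x,\partial Q)^2}\Big).$$

All implied constants in this section are absolute.

### 3.1. A holomorphic family of polynomials

Let $\zeta$ be the complex coordinate on $Q$. Fold each side of $Q$ about its midpoint. This produces a sphere $\Sigma$ in which all vertices become a single point $v$, and each midpoint becomes a cone point of angle $\pi$.

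Uniformize $\Sigma$ by a coordinate $z$ with $z(v)=\infty$, $z(x)=0$ and $dz/d\zeta=1$ at $x$. The quadratic differential $d\zeta^2$ is meromorphic on $\Sigma$. In $\mathbb C$ it has no zeros, and its poles are the midpoints $a_1,\dots,a_n$, all simple. Hence
$$d\zeta^2=\frac{dz^2}{P(z)},\qquad P(z)=\prod_{j=1}^n\Big(1-\frac z{a_j}\Big).$$
The surface $M(Q)$ is the affine curve $y^2=P(z)$ with the form $dz/y$.

For $\mu$ in the unit disc $\mathbb D$, let $Q_\mu$ be the image of $Q$ under $\zeta\mapsto\zeta+\mu\bar\zeta$. We use this map to identify the points and cylinders of $M(Q)$ with those of $M(Q_\mu)$. Applying the construction above to $Q_\mu$ gives a coordinate $z_\mu$ on $\Sigma$, a polynomial $P_\mu$ and roots $a_j(\mu)$. Areas are multiplied by $1-|\mu|^2$, so the modulus of $C$ in $M(Q_\mu)$ is
$$m_C\,p_\mu(\theta_C),\qquad p_\mu(\theta)=\frac{1-|\mu|^2}{|1+\mu e^{-2i\theta}|^2}. \tag{2}$$
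The function $p_\mu$ is the Poisson kernel on $\mathbb R/\pi\mathbb Z$.

The map $z_\mu\circ z_{\mu_0}^{-1}$ fixes $0$ and $\infty$. It is quasiconformal, with Beltrami coefficient
$$\frac{\mu-\mu_0}{1-\bar\mu_0\mu}\cdot\frac{P_{\mu_0}}{|P_{\mu_0}|}.$$
We use the Ahlfors–Bers theorem [Ah, Ch. V]: the quasiconformal map $f^{t\nu}$ with coefficient $t\nu$ fixing $0,1,\infty$ depends holomorphically on $t$, and
$$\frac{d}{dt}\Big|_{t=0}f^{t\nu}(a)=-\frac1\pi\int_{\mathbb C}\frac{\nu(w)\,a(a-1)}{w(w-1)(w-a)}\,dA(w).$$
Fix two points of $\Sigma\setminus\{x,v\}$, and let $a,b$ be their images under $z_\mu$. It follows that $a/b$ is holomorphic in $\mu$, and that
$$(1-|\mu|^2)\frac d{d\mu}\log\frac ab=-\frac1\pi\int_{\mathbb C}\frac{P_\mu(w)}{|P_\mu(w)|}\Big(\frac1{w(w-a)}-\frac1{w(w-b)}\Big)dA(w). \tag{3}$$
By Koebe's distortion theorem,
$$z_\mu(x+\varepsilon)/\varepsilon\longrightarrow1+\mu\qquad(\varepsilon\downarrow0), \tag{4}$$
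locally uniformly in $\mu$. So each $a_j(\mu)$ is itself holomorphic, and the functions
$$u_j(\mu)=-\log|a_j(\mu)|$$
are harmonic.

The function $1/|P_\mu|$ is subharmonic on the disc $|z|<\min_j|a_j|$ and equals $1$ at its centre. Its integral over $\mathbb C$ is the area of $Q_\mu$. Therefore $\pi\min_j|a_j|^2\le(1-|\mu|^2)\operatorname{area}Q$. This gives the first inequality below, and Koebe's quarter theorem gives the second:
$$\max_ju_j(\mu)\ge\frac12\log\frac{\pi}{(1-|\mu|^2)\operatorname{area}Q},\qquad \max_ju_j(0)\le\log\frac4{\operatorname{dist}(x,\partial Q)}. \tag{5}$$

So the maximum of $n$ harmonic functions grows linearly with hyperbolic distance. This requires large gradients. We will show that large gradients come only from cylinders through $x$.

### 3.2. Gradient bounds

On $\mathbb D$ we use the invariant gradient norm and Laplacian
$$\|\nabla u\|=(1-|\mu|^2)\,|\nabla_{\rm eucl}u|,\qquad \Delta=(1-|\mu|^2)^2\Delta_{\rm eucl}.$$
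Put $K=C_0\log^2n$, where $C_0$ is a sufficiently large absolute constant. Since $n\ge3$, we may assume $K\ge\max(100,2\log 2n)$.

**Lemma 4.** *Fix $\mu$, and label the roots so that the numbers $r_j=|a_j(\mu)|$ are nondecreasing. Then, at $\mu$,*
$$\|\nabla u_i\|\le K\quad(i\le2),\qquad \|\nabla(u_j-u_l)\|\le K\quad(j,l\ge3),$$
*and $\|\nabla u_j\|\le K+2\log(r_3/r_2)$ for every $j$.*

*Proof.* Write $P=P_\mu$ and
$$I(r)=\int_0^{2\pi}\frac{P(re^{i\varphi})}{|P(re^{i\varphi})|}e^{-2i\varphi}\,d\varphi .$$
The function $\frac1{w(w-a)}-\mathbf 1_{\{|w|>|a|\}}w^{-2}$ is integrable on $\mathbb C$. By scaling, its $L^1$ norm does not depend on $a$. Hence (3) gives, for $j\le l$,
$$\|\nabla(u_j-u_l)\|\le O(1)+\frac1\pi\int_{r_j}^{r_l}|I(r)|\frac{dr}r .$$
Taking $b=z_\mu(x+\varepsilon)$ in (3) and using (4), we also get
$$\|\nabla u_j\|\le O(1)+\frac1\pi\int_0^{r_j}|I(r)|\frac{dr}r .$$
Since $|I|\le2\pi$, it suffices to prove
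$$\int_{(0,r_2)\cup(r_3,\infty)}|I(r)|\frac{dr}r=O(\log^2n). \tag{6}$$

Let $k(r)$ be the number of $j$ with $r_j<r$. On a circle $w=re^{i\varphi}$ containing no root,
$$\arg P(w)=\text{const}+k(r)\varphi+\sum_{r_j<r}\arg\Big(1-\frac{a_j}w\Big)+\sum_{r_j>r}\arg\Big(1-\frac w{a_j}\Big).$$
For $0\le t<1$, the periodic function $\arg(1-te^{i\varphi})$ has total variation $4\arcsin t\le2\pi t$. On the domain in (6) we have $k(r)\ne2$, and so $|k(r)-2|\ge(k(r)+1)/4$. One integration by parts gives
$$|I(r)|\le2\pi\min\Big\{1,\ \frac4{k(r)+1}\sum_j\min\Big(\frac r{r_j},\frac{r_j}r\Big)\Big\}.$$

Consider the interval on which $2^i\le k(r)+1<2^{i+1}$, and let $R\le\infty$ be its right endpoint. Fewer than $2^{i+1}$ roots have $r_j<R$, and
$$\int_0^\infty\min(r/r_j,\,r_j/r)\,\frac{dr}r=2 .$$
So these roots contribute $O(1)$ to the integral over this interval. The remaining roots, if there are any, contribute at most
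$$2\pi\int_0^R\min\{1,4nr/R\}\frac{dr}r=O(\log n).$$
There are $O(\log n)$ such intervals, which proves (6). ∎

### 3.3. Detecting a cylinder

With $r_1\le\dots\le r_n$ as above, define the continuous function
$$D(\mu)=-\log\Big((r_1+r_2)\sum_{j\ge3}\frac1{r_j}\Big).$$
It satisfies
$$D\le\log(r_3/r_2)\le D+\log2n. \tag{7}$$

**Lemma 5.** *If $D(\mu)\ge K$, then $x$ lies in a special cylinder whose modulus in $M(Q_\mu)$ is at least $K/10$.*

*Proof.* Put $\rho=r_1+r_2$, $b=|a_1-a_2|/2$, $S_0=\log(2\rho/b)>0$ and $S=S_0+D/2$. For $\xi\in\mathbb C/2\pi i\mathbb Z$ let
$$z(\xi)=\frac{a_1+a_2}2+\frac{a_1-a_2}2\cosh\xi .$$
If $z(\xi)=0$, then $|\cosh\xi|\le\rho/(2b)$, so $|\operatorname{Re}\xi|\le S_0$.

If $|\operatorname{Re}\xi|\le S$, then $|z(\xi)|\le3\rho e^{D/2}$, so $|z(\xi)|\sum_{j\ge3}r_j^{-1}\le3e^{-D/2}$. Thus on this annulus the function
$$g(\xi)=\prod_{j\ge3}\big(1-z(\xi)/a_j\big)^{-1/2}$$
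is holomorphic and equals $1+O(e^{-D/2})$. The formula
$$y(\xi)=\frac{(a_1-a_2)\sinh\xi}{2\sqrt{a_1a_2}\,g(\xi)}$$
defines an embedding $\xi\mapsto(z(\xi),y(\xi))$ of the annulus into the curve $y^2=P_\mu(z)$. Under it, $dz/y=\sqrt{a_1a_2}\,g(\xi)\,d\xi$.

Write $g=\sum_kg_ke^{k\xi}$. Cauchy's estimates give $g_0=1+O(e^{-D/2})$, and $g_k=O(e^{-D/2-|k|S})$ for $k\ne0$. Put
$$\Phi(\xi)=\xi+\sum_{k\ne0}\frac{g_k}{kg_0}e^{k\xi}.$$
Then $dz/y$ is a constant multiple of $d\Phi$, and $\Phi(\xi+2\pi i)=\Phi(\xi)+2\pi i$. On the strip $|\operatorname{Re}\xi|\le S-1$, both $\Phi-\xi$ and $\Phi'-1$ are $O(e^{-D/2})$. If $C_0$ is large, $\Phi$ is therefore injective on this strip, and its image contains $\{|\operatorname{Re}\Phi|<S-2\}$.

This gives an embedded flat cylinder of modulus $(2S-4)/2\pi\ge D/10$. It contains both points over $z=0$, one of which is $x$. It also contains the midpoint $a_1=z(0)$. ∎

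### 3.4. Proof of Theorem 3

On the open set $\{D>0\}$ we have $r_2<r_3$, so the unordered pair of the two smallest roots is locally constant. Label it $\{1,2\}$. Then
$$D=-\log\sum_{i\le2<j}e^{u_j-u_i}.$$
On this set $D$ is smooth and superharmonic, and $\nabla D$ is a convex combination of the vectors $\nabla(u_i-u_j)$ with $i\le2<j$. Lemma 4 and (7) give
$$\|\nabla D\|\le3K+2D,\qquad \|\nabla(u_l+D)\|\le2K\quad(l\ge3). \tag{8}$$

Choose a smooth convex function $\psi$ with $\psi=0$ on $(-\infty,K]$, $\psi'=1$ on $[2K,\infty)$, and $\psi''\le2/K$. Put $v_j=u_j$ if $a_j$ is one of the two smallest roots, and $v_j=u_j+\psi(D)$ otherwise. Each $v_j$ is smooth on $\mathbb D$, because it is smooth on both $\{D<K\}$ and $\{D>0\}$. These functions have three properties.

- We have $\max_jv_j=\max_ju_j$, since $0\le\psi(D)\le\log(r_3/r_2)$.
- We have $\|\nabla v_j\|\le13K$. Where $D\le2K$, use $\|\nabla u_j\|\le6K$ and $\|\nabla\psi(D)\|\le7K$. Where $D\ge2K$, use Lemma 4 for the two smallest roots and the second bound in (8) for the others.
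- We have $\Delta v_j\le98K\,\mathbf 1_{\{D\ge K\}}$, since $\Delta\psi(D)\le\psi''(D)\|\nabla D\|^2$ on $\{D>0\}$.

Let $\beta=(13K)^{-2}$ and $\Psi=\beta^{-1}\log\sum_je^{\beta v_j}$. Then
$$\max_ju_j\le\Psi\le\max_ju_j+169K^2\log n \tag{9}$$
and
$$\Delta\Psi\le\beta\max_j\|\nabla v_j\|^2+\max_j\Delta v_j\le1+98K\,\mathbf 1_{\{D\ge K\}}. \tag{10}$$

Define $r\in(0,1)$ by $1-r^2=e^{-T}$, and put
$$G(f)=\frac1{2\pi}\int_{|\mu|<r}f(\mu)\log\frac r{|\mu|}\,\frac{dA(\mu)}{(1-|\mu|^2)^2}.$$
By Green's formula, $G(\Delta U)$ is the mean of $U$ on $|\mu|=r$ minus $U(0)$. Taking $U=-\log(1-|\mu|^2)$, for which $\Delta U=4$, gives $G(1)=T/4$. Taking $U=\Psi$ and using (5), (9) and (10) gives
$$\frac T2-O\Big(\log^5n+\log\frac{\operatorname{area}Q}{\operatorname{dist}(x,\partial Q)^2}\Big)\le\frac T4+98K\,G(\mathbf 1_{\{D\ge K\}}). \tag{11}$$

For a special cylinder $C\ni x$, put $Y_C(\mu)=10\,m_Cp_\mu(\theta_C)/K$. By (2) and Lemma 5, the horodiscs $\{Y_C\ge1\}$ cover $\{D\ge K\}$. We have $p_\mu\le4e^T$ on $|\mu|<r$, so only cylinders with $m_C\ge e^{-T}$ have horodiscs that meet this disc.

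The function $Y_C$ is positive and harmonic, with $\|\nabla Y_C\|=2Y_C$. Let $U_C=Y_C$ where $Y_C\le1$, and $U_C=1+\log Y_C$ elsewhere. Then $U_C$ is positive and of class $C^1$, and $\Delta U_C=-4\cdot\mathbf 1_{\{Y_C\ge1\}}$ in the sense of distributions. Hence
$$4\,G(\mathbf 1_{\{Y_C\ge1\}})\le U_C(0)\le Y_C(0)=10\,m_C/K .$$
So the last term of (11) is at most $245$ times the sum in Theorem 3. This proves the theorem, with $c_1=1/980$. ∎

## 4. Proof of Theorem A

Let $X\to M(Q)$ be a connected cover of degree $d<\infty$, and let $\phi\in C_c^\infty(X)$ be real with $\int\phi=0$. For almost every $(x,\theta)$, the forward and backward Birkhoff averages of $\phi$ converge to a common limit $\phi^*(x,\theta)$.

We prove that $\phi^*\le0$ almost everywhere. Applying this to $-\phi$ as well gives $\phi^*=0$. A countable family of such $\phi$ is dense among the mean-zero functions in $L^2(X)$, so the theorem then follows from Fubini's theorem and the mean ergodic theorem.

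Suppose instead that $\phi^*>0$ on a set of positive measure. Then there are $b,L_0>0$ and a set $\widetilde{\mathcal G}\subset X\times\mathbb R/\pi\mathbb Z$ of positive measure with the following property. For $(\tilde x,\theta)\in\widetilde{\mathcal G}$, on each of the two rays from $\tilde x$ in direction $\theta$, every initial segment of length at least $L_0$ has $\phi$-average at least $b$.

Project $\widetilde{\mathcal G}$ to $M(Q)\times\mathbb R/\pi\mathbb Z$. After replacing $Q$ by $-Q$ if necessary, the part $\mathcal G$ of the image that lies over $Q^\circ$ has positive measure. From now on, constants may depend on all these data, but not on the scale $T$.

**Step 1: finite approximations.** Put $n_T=N(e^{-T})$, and let $\mathcal T$ be the set of powers of two $T$ with $n_T\le T^2$. By (1) and the monotonicity of $N$, the sum of $T/n_T$ over all powers of two diverges. The terms with $n_T>T^2$ have finite sum. Therefore
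$$\sum_{T\in\mathcal T}T/n_T=\infty. \tag{12}$$
Below, $T$ is always a large element of $\mathcal T$.

Let $Q_T$ be the closed convex hull of $s_1,\dots,s_{n_T}$. Its sides are these segments and at most $n_T$ *chords*, which span the remaining arcs of $\partial Q$. The chords have total length at most $e^{-T}$. Each compact subset of $Q^\circ$ lies in $Q_T^\circ$ for large $T$.

Let $\mathcal C_T$ be the set of special cylinders of $M(Q_T)$ with $e^{-T}\le m_C\le1$. Applying Lemma 1 at each midpoint gives
$$\sum_{C\in\mathcal C_T}m_C\le2e\pi\,n_TT. \tag{13}$$

**Step 2: the cylinders reach every set of directions.** Let $W_C$ be the arc $|\theta-\theta_C|<m_C/(4d)$. For $x\in Q_T^\circ$ put
$$\rho_T(x,\theta)=\frac1T\,\#\{C\in\mathcal C_T:\ x\in C,\ \theta\in W_C\},$$
and put $\rho_T=0$ for other $x\in Q^\circ$. By Lemma 1, each range $e^{-k}\le m_C\le e^{1-k}$ contributes at most two cylinders to this count. So $0\le\rho_T\le2$.

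Fix $x\in Q^\circ$ and $\mu\in\mathbb D$. Apply Theorem 3 to the polygon $(Q_T)_\mu$, with $T-\log\max_\theta p_\mu(\theta)$ in place of $T$. This polygon has at most $2T^2$ sides, so by (2),
$$\sum_{C\in\mathcal C_T,\ C\ni x}m_C\,p_\mu(\theta_C)\ge c_1T-o(T).$$
Here we have dropped the at most one cylinder through $x$ with $m_C>1$. Its modulus $A_C/\ell_C^2$ is bounded independently of $T$, because $\ell_C\ge\operatorname{dist}(x,\partial Q_T)$.

Since $p_\mu$ is Lipschitz and $\sum m_C^2\le14$ by Lemma 1, it follows that
$$\liminf_T\int\rho_T(x,\theta)\,p_\mu(\theta)\,d\theta\ge\frac{c_1}{2d}.$$
Put $c_2=c_1/(2\pi d)$. The Poisson extension of any weak-* limit point of $\rho_T(x,\cdot)$ in $L^\infty$ is thus at least $c_2$ throughout $\mathbb D$. So each such limit point is at least $c_2$ almost everywhere. Hence
$$\liminf_T\int_E\rho_T(x,\theta)\,d\theta\ge c_2|E|$$
for every measurable set $E$ of directions. Fatou's lemma now gives
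$$\liminf_T\int_{\mathcal G}\rho_T\ge c_2|\mathcal G|. \tag{14}$$

**Step 3: selecting cylinders.** Put $\kappa=c_2/8$. Let $\mathcal B_T$ be the set of $C\in\mathcal C_T$ such that
$$m_C\le e^{-\kappa T},\qquad A_C\ge T^{-3},\qquad \big((C\cap Q_T^\circ)\times W_C\big)\cap\mathcal G\ne\emptyset .$$
A cylinder $C$ contributes at most $A_Cm_C/T$ to the integral in (14). The cylinders that violate the first condition contribute at most $2\kappa+2/T$ to $\rho_T$ at each point. By (13), those that violate the second contribute $O(1/T)$ to the integral. Those that violate the third contribute nothing. Thus
$$\sum_{C\in\mathcal B_T}A_Cm_C\ge c_3T$$
for some $c_3>0$. By Cauchy–Schwarz and (13),
$$\sum_{C\in\mathcal B_T}A_C^2m_C\ge\frac{(c_3T)^2}{2e\pi\,n_TT}=c_4\frac T{n_T}. \tag{15}$$

Every $C\in\mathcal B_T$ satisfies
$$w_C\ge T^{-3/2}e^{-T/2}>e^{-T},\qquad w_C=O(e^{-\kappa T/2}),\qquad \ell_C\ge T^{-3/2}e^{\kappa T/2}. \tag{16}$$

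A chord ends at vertices, so if it meets $C$ it crosses $C$ completely. By (16), all chords are too short for this. Therefore $C$ is also an open subset of $M(Q)$.

Each of the two boundary components of $C$ contains a vertex of $Q_T$. Such a vertex is an endpoint of some $s_k$, so it is not a point of $M(Q)$. Hence $C$ cannot be widened in $M(Q)$, and it is a cylinder of $M(Q)$.

**Step 4: the selected cylinders are badly distributed.** Let $C\in\mathcal B_T$. Choose $(\tilde x,\theta)\in\widetilde{\mathcal G}$ with $\tilde x$ over $C$ and $\theta\in W_C$. Let $\widetilde C$ be the component of the preimage of $C$ that contains $\tilde x$. It is a cylinder of $X$, of width $w_C$ and circumference between $\ell_C$ and $d\ell_C$.

During one full turn around $\widetilde C$, a trajectory in direction $\theta$ moves transversally by at most
$$d\ell_C\tan\big(m_C/(4d)\big)<w_C/2 .$$
So one of the two rays from $\tilde x$ makes a full turn inside $\widetilde C$. The average of $\phi$ over this turn differs by at most $w_C\|\nabla\phi\|_\infty$ from its average over any closed geodesic of $\widetilde C$. By (16), for large $T$ the turn has length at least $L_0$ and this error is at most $b/2$. Hence $\phi_{\widetilde C}\ge b/2$. Also
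$$A_{\widetilde C}^2\,m_{\widetilde C}=A_{\widetilde C}\,w_C^2\ge A_C^2m_C .$$

A cylinder $C$ can belong to $\mathcal B_T$ only if $\kappa T\le\log(1/m_C)\le T$. This happens for a bounded number of $T\in\mathcal T$. By (12) and (15), the sum in Lemma 2 for the surface $X$ diverges. This contradiction proves Theorem A. ∎

## 5. Proof of Theorem C

We work on $\mathbb R/\mathbb Z$ and put $\iota_\alpha(x)=\alpha-x$. The map $F_{\mathcal I}\circ R_\alpha$ is conjugate to $R_\alpha\circ F_{\mathcal I}=\iota_\alpha\circ J$. So it suffices to find a nonconstant bounded function that is invariant under both $\iota_\alpha$ and $J$.

If $x<y$ lie outside all intervals of $\mathcal I$ and $x+y=\alpha$, then $[x,y]$ is invariant. Under our decay condition there are far too few such pairs. We replace them by long orbit segments.

### 5.1. The construction

For $n\ge1$ put
$$h_n=2^{2^n},\qquad E_n=2^{h_n},\qquad K_n=3^nh_n .$$
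The only *gap* of level $0$ is $[0,1]$. Divide each gap of level $n-1$ into $K_n$ equal *cells*, and call their length $\delta_n$. The initial closed subinterval of length $g_n=\delta_n/E_n$ of a cell is a gap of level $n$. The interior of the rest of the cell is a *fold* of level $n$. Let $\mathcal I$ be the family of all folds, listed by level after the two undivided sides of $Q_{\mathcal I}$.

The union $Z_n$ of the gaps of level $n$ has measure at most $1/E_n$. The number of these gaps is
$$G_n=K_1\cdots K_n\le3^{n^2}h_n^2=h_{n-1}^{4+o(1)}.$$
There are at most $2G_n$ folds of level at most $n$. So for $1/E_n\le\varepsilon<1/E_{n-1}$,
$$N(\varepsilon)\le2G_n+2\le(\log(1/\varepsilon))^{4+o(1)} .$$

### 5.2. Paths and bands

An *$n$-path* for $\alpha$, with $r$ steps, is a sequence $x_1,x_1^*,\dots,x_r,x_r^*$ such that:

- $x_i^*=\iota_\alpha x_i$ and $x_{i+1}=Jx_i^*$;
- the ends $x_1$ and $x_r^*$ lie in the interior of $Z_n$;
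- all other points lie in folds of level at most $n$.

Its *itinerary* is the list of gaps and folds that it visits. An *$n$-band* is an open interval $B$ all of whose points start $n$-paths with the same itinerary.

For a fixed itinerary, each point of the path is an affine function of $(x_1,\alpha)$. Its slope in $x_1$ is $\pm1$, and its slope in $\alpha$ has absolute value at most $r$. The last point is
$$\sigma(x_1)=r\alpha-x_1+\text{const}. \tag{17}$$

For $m>n$, an $m$-path *crosses* the $n$-band $B$ if it is a concatenation of an odd number of paths of $B$, traversed alternately forwards and backwards, beginning forwards. If all paths of a band $B'$ cross $B$, then every path that crosses $B'$ also crosses $B$.

**Lemma 6.** *Let $B$ be an $n$-band that is the middle third of an interval $\widehat B\subset Z_n$, with $\sigma(B)\cap\widehat B=\emptyset$. Suppose that for every $m>n$ some $m$-path crosses $B$. Then $\iota_\alpha\circ J$ is not ergodic.*

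*Proof.* Take an $m$-path crossing $B$. Let $\chi_m(x)=(-1)^k$, where $k$ is the number of points of the path in $[0,x)$, counted with multiplicity.

The map $\iota_\alpha$ reflects each of $(0,\alpha)$ and $(\alpha,1)$ in place, and it pairs up the points of the path. So for almost every $x$, an even number of these points lies between $x$ and $\iota_\alpha x$. Thus $\chi_m\circ\iota_\alpha=\chi_m$ almost everywhere. Similarly, $J$ pairs up the points of the path in each fold of level at most $m$. Thus $\chi_m\circ J=\chi_m$ almost everywhere outside $Z_m$.

The path has an odd number of points in $\widehat B$, and all of them lie in $B$. So $\chi_m$ takes opposite constant values on the two outer thirds of $\widehat B$. Since $|Z_m|\to0$, any weak-* limit point of $(\chi_m)$ is nonconstant and invariant under both $\iota_\alpha$ and $J$. ∎

**Lemma 7.** *For every $\alpha$ and every $n\ge1$ there is an $n$-band $B$ of length at least $g_n/8$ with $B\cap\sigma(B)=\emptyset$.*

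*Proof.* Let $J_n$ equal $J$ on the folds of level at most $n$, and the identity elsewhere. Then $\iota_\alpha J_n$ is a measure-preserving bijection of the circle. These folds and the gaps of level $n$ have at most $3G_n$ endpoints in total. For each endpoint, mark the first point of its backward orbit that lies in the interior of $Z_n$, if there is one.

The marks cut the interior of $Z_n$ into at most $4G_n$ intervals. The iterates of each interval avoid all endpoints up to and including the first return to $Z_n$, which occurs by Poincaré recurrence. So each interval is an $n$-band. One of them has length at least $g_n/4$. On it, $\sigma$ is the restriction of a reflection of the circle. One of its open halves contains no fixed point of that reflection, and this half is the required band. ∎

### 5.3. A lemma on rotations

Write $\|y\|$ for the distance from $y$ to $\mathbb Z$, and put $\tau(y)=\{y\}-\frac12$.

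**Lemma 8.** *Let $h\ge H\ge5$ be integers, $E=2^h$ and $\eta=1/E$. For all $\beta\in\mathbb R/\mathbb Z$ outside a set of measure $O(1/H)$, there are an odd integer $k$ and an open interval $Y\subset(-\eta/2,\eta/2)$ of length $\eta/(2H^2)$ such that, for all $y\in Y$:*

1. *$k$ is the least positive integer with $\|k\beta-y\|\le\eta/2$;*
2. *$\sum_{i=1}^j(-1)^i\tau(i\beta-y)=O(Hh\log h)$ for all $j\le k$.*

*The implied constants are absolute.*

*Proof.* We require $\beta$ to be irrational and to satisfy four conditions:

- (a) $\|q\beta\|>1/(HE)$ for $1\le q\le4E$;
- (b) $\|q\beta\|>1/(H^2E)$ for $1\le q\le2HE$;
- (c) $q\|2q\beta\|\ge h^{-2}$ for $1\le q\le HE$;
- (d) the sum of $(q\|2q\beta\|)^{-1}$, over those $q\le HE$ with $h^{-2}\le q\|2q\beta\|\le1$, is at most $Hh\log h$.

Union bounds show that (a), (b) and (c) fail on sets of measure $O(1/H)$. The sum in (d) has integral at most $\sum_{q\le HE}4q^{-1}\log h=O(h\log h)$. So Markov's inequality gives the same bound for (d).

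By Dirichlet's theorem there is a reduced fraction $p_0/q_0$ with $q_0\le HE$ and $|q_0\beta-p_0|\le1/(HE)$. By (a), $q_0>4E$. For $1\le i\le q_0$, the point $i\beta$ is within $1/q_0$ of $ip_0/q_0$. These points therefore meet every arc of length $\eta$. So all return times of $R_\beta$ to such an arc are at most $HE$.

We use Slater's three-gap theorem [Sl]. Let $q,q'$ be the least positive integers with $a=\{q\beta\}<\eta$ and $b=\{-q'\beta\}<\eta$ respectively. Then the first return time to $[0,\eta)$ equals
$$q\ \text{ on }[0,\eta-a),\qquad q+q'\ \text{ on }[\eta-a,b),\qquad q'\ \text{ on }[b,\eta).$$
Kac's formula gives $qb+q'a=1$. Writing $a=q\beta-p$ and $b=p'-q'\beta$, we get $qp'-q'p=1$. Hence exactly two of the numbers $q,q',q+q'$ are odd.

The two corresponding intervals have total length $a$, $b$, or $2\eta-a-b$, and
$$2\eta-a-b\ge|a-b|\ge\|(q+q')\beta\| .$$
By (b), the total exceeds $\eta/H^2$ in each case. So one of the two intervals has length greater than $\eta/(2H^2)$. Translating by $-\eta/2$ and changing sign gives an interval $Y$ satisfying claim 1, with $k\le HE$.

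The sum in claim 2 is a difference of two Birkhoff sums of $\tau$ over $R_{2\beta}$, each of length at most $HE$. Let $q_i$ now denote the continued fraction denominators of $2\beta$. By the greedy expansion, such a sum splits into blocks of lengths $q_i\le HE$, with at most
$$q_{i+1}/q_i\le(q_i\|2q_i\beta\|)^{-1}$$
blocks of length $q_i$. By the Denjoy–Koksma inequality [He, Ch. VI], each block contributes at most $\operatorname{Var}\tau=2$ in absolute value. Conditions (c) and (d) now give claim 2. ∎

### 5.4. Nested bands

Put $w_n=g_n/(6n^4)$. Let $\widehat B$ be an $n$-band for $\alpha_0$, of length $3w_n$ and with $r$ steps. Let $B$ be its middle third. Let $\Omega\ni\alpha_0$ be the half-open dyadic interval with
$$w_n/2\le r|\Omega|<w_n .$$
When $\alpha$ moves from $\alpha_0$ to another point of $\Omega$, each point of a path starting in $B$ moves by less than $w_n$. It therefore stays in the interval swept out, at $\alpha_0$, by the corresponding points of the paths of $\widehat B$. In particular, $B$ is an $n$-band with the same itinerary for all $\alpha\in\Omega$. We call $(\Omega,B)$ a *stable pair* of level $n$.

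**Lemma 9.** *Let $(\Omega,B)$ be a stable pair of sufficiently large level $n$. There is a family of stable pairs $(\Omega',B')$ of level $n+1$ such that:*

- *the intervals $\Omega'$ are disjoint, lie in $\Omega$, and cover all but a proportion $O(n^{-2})$ of $\Omega$;*
- *for each $\alpha\in\Omega'$, all paths of $B'$ cross $B$.*

*Proof.* Measure lengths in units of $\delta_{n+1}$, and put $\eta=1/E_{n+1}$. On $B$, take as origin the centre of a gap of level $n+1$ within one unit of the midpoint of $B$. On the gap of level $n$ containing $\sigma(B)$, take as origin the centre of any fixed gap of level $n+1$.

In both coordinates, the gaps of level $n+1$ are given by $\|y\|\le\eta/2$, and $J(y)=y-2\tau(y)$ on the folds between them. By (17),
$$\sigma(y)=\beta-y,\qquad \beta=r\alpha/\delta_{n+1}+\text{const}.$$
As $\alpha$ runs through $\Omega$, the number $\beta$ runs through an interval of length at least $w_n/(2\delta_{n+1})\ge1$. Hence Lemma 8, with $h=h_{n+1}$ and $H=(n+1)^2$, applies for all $\alpha_0\in\Omega$ outside a proportion $O(n^{-2})$. Fix such an $\alpha_0$, with its $k$ and $Y$.

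Start at $y\in Y$ and follow the paths of $B$ alternately forwards and backwards, applying $J$ between consecutive traversals. The ends of the successive traversals satisfy $y_1=\beta-y$ and $y_{i+1}=\beta-J(y_i)$. So $y_i\equiv i\beta-y\pmod1$. Let $t_i$ be the end of the $i$th traversal that lies on the side of $B$. Then
$$t_1=y,\qquad t_{i+1}=t_i-2(-1)^i\tau(y_i).$$
This description is valid as long as the points $t_i$ stay in $B$. By Lemma 8, $|t_i|=O(n^22^nh_{n+1})$ for $i\le k$. The length of $B$ is $3^{n+1}h_{n+1}/(6n^4)$ units. So for large $n$ they do stay in $B$.

A gap of level $n+1$ is reached for the first time after $k$ traversals, and $k$ is odd. The itinerary is constant on $Y$ by continuity. Therefore $Y$ is an $(n+1)$-band whose paths cross $B$. Its length in the original units is $3w_{n+1}$.

Form the corresponding stable pair $(\Omega',B')$. Both $\Omega'$ and $\Omega$ are dyadic and contain $\alpha_0$, and $|\Omega'|<w_{n+1}/r\le|\Omega|$. So $\Omega'\subset\Omega$. By the observation before the lemma, for $\alpha\in\Omega'$ the points $t_i$ of a path of $B'$ still lie in $B$. So these paths still cross $B$.

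Finally, keep the maximal intervals among the dyadic intervals $\Omega'$ so obtained, with one band for each. ∎

To finish the proof of Theorem C, fix a large $n$. By Lemma 7, every $\alpha_0$ has an $n$-band $\widehat B$ of length $3w_n$ that is disjoint from its image. Form the stable pairs and keep the maximal dyadic intervals. This partitions $[0,1)$ into intervals $\Omega$, each with a band $B$ such that $\sigma(B)\cap\widehat B=\emptyset$ for all $\alpha\in\Omega$.

Now apply Lemma 9 repeatedly. Outside a set of $\alpha$ of measure $O(\sum_{m\ge n}m^{-2})=O(1/n)$, we obtain bands of all levels $m>n$ whose paths cross $B$. By Lemma 6, $\iota_\alpha\circ J$ is non-ergodic for these $\alpha$. Letting $n\to\infty$ proves Theorem C. ∎

## 6. Proof of Proposition D

For $n\ge0$, let $C_n$ be a horizontal flat cylinder of height $1$ and circumference $(2/3)^n$. Close the bottom of $C_0$ by the identification $x\sim-x$. Divide the top of $C_n$ into $20^{n+1}$ equal cells, and call their length $\delta_n$, so that $\delta_{n+1}=\delta_n/30$. Fold the first third of each cell about its midpoint, and call the other two thirds a *gate*. Glue the gates, by translations and in cyclic order, to the bottom of $C_{n+1}$.

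By induction, the union of $C_0,\dots,C_n$, before the identifications on the top of $C_n$, is a disc. So the resulting surface $\Sigma$ is a plane. It is complete, has finite area, and has cone angles $\pi$ and $3\pi$. The nested annuli $C_n$ have moduli tending to infinity, so $\Sigma$ is conformally $\mathbb C$. Its orienting double cover $M$ is therefore a connected, complete, parabolic translation surface of finite area, with cone angles $6\pi$.

The horizontal direction is clearly non-ergodic. Fix any other direction. We construct nested closed intervals $I_n$ of length $3\delta_n$. Each $I_n$ parametrizes a family of parallel nonsingular leaf segments whose two ends move isometrically along the top of $C_n$.

For $I_0$, take leaves passing once through the bottom of $C_0$, away from its two cone points. Suppose $I_n$ is given. For either end, the condition that it lies in an open gate is $\delta_n$-periodic in the parameter, and holds on one interval of length $2\delta_n/3$ per period. So both conditions hold on at most two intervals per period, of total length at least $\delta_n/3$. Hence $I_n$ contains an open interval of length at least $\delta_n/6=5\delta_{n+1}$ on which both hold. Choose $I_{n+1}$ inside it, and extend both ends of the leaves across $C_{n+1}$.

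A point of $\bigcap_nI_n$ gives a nonsingular leaf that tends to infinity at both ends. By the Jordan curve theorem, this leaf separates $\Sigma$ into two nonempty open sets, and each of them is a union of leaves. Their preimages in $M$ are disjoint invariant sets of positive area. ∎
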